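\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}(2)}
\newcommand{\psl}{\mathrm{PSL}(2,\R)}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Cu}{\mathcal{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\spl}{\mathfrak{sp}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cl}{Cl}
\renewcommand{\setminus}{\smallsetminus}

\title[Subgroups containing a multi-twist]{Orbits and invariant measures of subgroups containing a multi-twist on Deroin-Tholozan and $\SU$ representations}
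\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the subgroups of a mapping class group that contain a multi-twist act on Deroin-Tholozan components and on $\SU$-character varieties. Either the subgroup has a finite orbit of curves, or there is an algebraic subset of codimension at least two outside of which every orbit is dense and the Goldman measure is the only invariant probability measure. In the second case the action is strongly ergodic. In particular, two Dehn twists generate an ergodic subgroup, whatever the dimension.
\end{abstract}

\maketitle

\section{Introduction}

The mapping class group of a surface acts on character varieties and preserves the Goldman symplectic measure. Deroin-Tholozan \cite{DT19} found compact components in the relative $\psl$-character varieties of the $n$-punctured sphere. Maret \cite{Mar22} proved that the action on them is ergodic, and that $2(n-3)$ well-chosen Dehn twists already generate an ergodic subgroup. It is natural to ask which subgroups are ergodic, and what can be said of their individual orbits and invariant measures. This paper decides the first question for all subgroups that contain a multi-twist, and answers the second away from an algebraic subset.

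\subsection{The result}

Throughout, the surface $\Sigma$ and the manifold $M$ are as in one of the following cases.
\begin{itemize}
\item $\Sigma$ is a sphere with $n\geq5$ punctures, and $M$ is the Deroin-Tholozan component with peripheral rotation angles $\alpha\in(0,2\pi)^n$, where $\alpha_1+\ldots+\alpha_n>2\pi(n-1)$.
\item $\Sigma$ is a sphere with $n\geq 5$ punctures, and $M$ is the space, assumed nonempty, of conjugacy classes of irreducible $\SU$-representations with prescribed peripheral traces in $(-2,2)$.
\item $\Sigma$ is closed, oriented, of genus $g\geq3$, and $M$ is the space of conjugacy classes of irreducible $\SU$-representations.
\end{itemize}
No genericity is assumed on the peripheral data. We write $\nu$ for the Goldman measure of total mass one and $\Mod(\Sigma)$ for the pure mapping class group.

A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves. A \emph{multi-twist} is a product $\tau_{a_1}^{n_1}\cdots\tau_{a_k}^{n_k}$ of Dehn twists along $k\geq1$ distinct disjoint curves, with nonzero exponents of arbitrary signs. We call a subgroup of $\Mod(\Sigma)$ \emph{irreducible} if no curve has a finite orbit. Our main result is

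\begin{thmx}\label{thm:main}
Let $\Gamma$ be an irreducible subgroup of $\Mod(\Sigma)$ that contains a multi-twist. There is an algebraic subset $\N\subset M$ of codimension at least two, invariant under the normalizer of $\Gamma$, such that the following holds.
\begin{enumerate}
\item The $\Gamma$-orbit of every point of $M\setminus\N$ is dense in $M$.
\item The only $\Gamma$-invariant probability measure on $M\setminus \N$ is $\nu$.
\item The action of $\Gamma$ on $(M,\nu)$ is ergodic, and even strongly ergodic.
\end{enumerate}
\end{thmx}

Strong ergodicity means that $\nu(A_j)(1-\nu(A_j))\to0$ for every sequence of Borel sets with $\nu(\gamma A_j\triangle A_j)\to0$ for all $\gamma\in\Gamma$. Irreducibility is necessary for each of the three conclusions, because the sum of the traces over a finite orbit of curves is a nonconstant invariant function. The set $\N$ can be nonempty (Remark~\ref{rem:fixed}).

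The group $\Gamma$ may be very small. As a special case of Theorem~\ref{thm:main}, the number $2(n-3)$ of \cite{Mar22} drops to its optimal value.

\begin{thmx}\label{thm:two}
Let $a,b$ be two curves that fill $\Sigma$, and let $p,q$ be nonzero integers. The conclusions of Theorem~\ref{thm:main} hold for $\langle\tau_a^p,\tau_b^q\rangle$.
\end{thmx}

For normal subgroups, such as the point-pushing groups of a sphere, the Johnson kernel, or the group generated by the $p$th powers of all Dehn twists, the set $\N$ is controlled by known results on the whole mapping class group.

\begin{thmx}\label{thm:normal}
Let $\Gamma$ be a normal subgroup of $\Mod(\Sigma)$ that contains a multi-twist.
\begin{enumerate}
\item On a Deroin-Tholozan component, every point with an infinite $\Mod(\Sigma)$-orbit has a dense $\Gamma$-orbit. Every ergodic $\Gamma$-invariant probability measure is $\nu$ or has finite support.
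\item If $\Sigma$ is closed, every representation with dense image in $\SU$ has a dense $\Gamma$-orbit.
\end{enumerate}
\end{thmx}

Theorem~\ref{thm:main} also applies to the monodromy group of any non-isotrivial algebraic family of Riemann surfaces that degenerates to a nodal one. Such a group is irreducible \cite{Shi97}, and a power of the local monodromy at the degeneration is a multi-twist. This covers the Veech groups of all Teichm\"uller curves in genus at least three, and every non-isotrivial family of $n$-pointed spheres, since $\mathcal M_{0,n}$ is affine.

The proof has three steps.
\begin{enumerate}
\item An irreducible subgroup preserves no hypersurface of the complex character variety.
\item The derivative of a multi-twist contains a nilpotent shear. At a generic point, the shears of the multi-twists in $\Gamma$ generate the whole symplectic Lie algebra. We see this by looking at their poles, which lie where a curve has parabolic image.
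\item The directions in which an orbit closure or an invariant measure spreads are invariant under these shears. So they form the zero subspace or the whole tangent space.
\end{enumerate}

\subsection{Historical remarks}

Goldman \cite{Gol97} proved that $\Mod(\Sigma)$ is ergodic on $\SU$-character varieties. The proof by Goldman-Xia \cite{GX11}, which \cite{Mar22} follows, compares Dehn twists with Hamiltonian flows. We use that comparison too. Ergodicity was later established for particular large subgroups: the Johnson kernel by Funar-March\'e \cite{FM13}, the Torelli group by Bouilly \cite{Bou20}, and the monodromy of sufficiently ample Lefschetz pencils by Banerjee \cite{Ban26}. The last two results hold for all compact semisimple targets. Monodromy groups of algebraic families are the subject of a density conjecture of Katzarkov-Pantev-Simpson \cite{KPS03} and are discussed in Filip's survey \cite{Fil25}. Forni-Goldman-Lawton-Matheus \cite{FGLM26} study certain Veech groups infinitesimally.

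Orbit closures of the whole group were studied by Previte-Xia \cite{PX02} and Golsefidy-Tamam \cite{GT} for $\SU$. On Deroin-Tholozan components, Bouilly-Faraco-Maret \cite{BFM24} proved that infinite $\Mod(\Sigma)$-orbits are dense, and Bouilly-Maret \cite{BM26} treated invariant measures. For general subgroups, the closest results that we know concern varieties of dimension two. They are due to Cantat-Dujardin \cite{CD}, for groups of automorphisms with a parabolic element, and to Cantat-Dupont-Martin-Baillon \cite{CDM24}, for Markov surfaces. Theorem~\ref{thm:main} is modelled on them.

There are also negative results. A single pseudo-Anosov element need not be ergodic on a relative character variety (see \cite[\S2]{Gol06}). Saadi \cite{Saa24} found filling systems of curves whose twists are not ergodic, on the representation variety in genus two and on the character variety of a non-orientable surface. By Theorem~\ref{thm:main}, this cannot happen on $M$.

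We do not treat subgroups without multi-twists, targets of higher rank, or the dynamics inside $\N$.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects facts on trace functions and multi-twists. In Section~\ref{sec:skeleton} we state two algebraic lemmata and deduce the theorems from them. They are proved in Sections~\ref{sec:hyp} and~\ref{sec:key}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The complex character variety}

Let $R$ be the variety of representations $\pi_1(\Sigma)\to\SL(2,\C)$. If $\Sigma$ is a sphere, we require the peripheral traces to be given numbers $t_1,\ldots,t_n\in(-2,2)$. Let $X$ be the algebraic quotient of $R$ by conjugation. It is an irreducible normal affine variety; see \cite[\S11]{Sim94} and \cite{RBC96} for closed surfaces, and Lemma~\ref{lem:irr} for spheres. Its dimension is $2d$, with $d=3g-3$ or $d=n-3$.

The irreducible characters form a smooth open set $X^\circ$, over which $R$ is a principal $\mathrm{PSL}(2,\C)$-bundle. Its complement has codimension at least two. The set $X^\circ$ carries Goldman's algebraic symplectic form $\omega$ \cite{Gol84}. Complex conjugation acts on $X$ and commutes with $\Mod(\Sigma)$. A \emph{hypersurface} is an irreducible closed subvariety of codimension one.

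In all three cases, $M$ is a connected open subset of the real points of $X^\circ$, and it has finite volume. In particular $M$ is Zariski dense in $X$. For $\SU$, see \cite{MS80,Hue95}. For a Deroin-Tholozan component, fix a lift to $\SL(2,\R)$ of the conjugacy class of each of the first $n-1$ peripheral elements. This lifts the representations, and the class of the last peripheral element is constant because $M$ is connected. The representations have nonzero volume \cite{DT19}, so they are irreducible and no two of them are conjugate by an orientation-reversing isometry. Thus $M$ embeds equivariantly in $X^\circ$.

For a curve $c$, let $f_c([\rho])=\tr\rho(c)$. It takes values in $[-2,2]$ on $M$; for Deroin-Tholozan components see \cite{DT19,Mar22}. A \emph{multi-curve} $m$ is a possibly empty family of disjoint curves, with repetitions allowed, and $f_m$ is the product of their traces.

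\begin{thm}[\cite{PS00,CM12}]\label{thm:basis}
The functions $f_m$ form a linear basis of $\C[X]$.
\end{thm}

For spheres, the references give a basis for the free group, in which peripheral curves are allowed, and one specializes their traces to the $t_i$. The group $\Mod(\Sigma)$ permutes the basis. It follows at once that traces of distinct disjoint curves are algebraically independent, and that the following holds.

\begin{lem}\label{lem:finite}
Let $G$ be a subgroup of $\Mod(\Sigma)$. If the line spanned by $P\in\C[X]$ has a finite $G$-orbit, then $P$ is a polynomial in the traces of curves that have a finite $G$-orbit.
\end{lem}

We also use that a curve which crosses one of the curves of a multi-twist $\sigma$ has an infinite $\langle\sigma\rangle$-orbit \cite[Lemma 4.2]{Iva92}.

\subsection{Relation to symplectic geometry}

Given $\zeta\in \SL(2,\C)$ commuting with $\rho(c)$, one can cut the flat bundle of $\rho$ along $c$ and reglue it by $\zeta$. This is called \emph{bending by $\zeta$}. The twist $\tau_c$ is bending by $\rho(c)$.

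Where $f_c\neq\pm2$, write $f_c=2\cos\vartheta_c$ and $\rho(c)=\exp(\vartheta_cu)$ with $u^2=-I$. The function $\vartheta_c$ is multivalued on $X$. On $M$ we take it in $(0,\pi)$. By \cite{Gol86}, after scaling $\omega$, the Hamiltonian flow $\Phi_c^s$ of $\vartheta_c$ is bending by $\exp(su)$. The Hamiltonian vector fields $\xi_c$ of $f_c$ and $\eta_c$ of $\vartheta_c$ are related by
\[
\eta_c=-\xi_c/\sqrt{4-f_c^2}.
\]
Up to a constant, $\xi_c([\rho])$ is the image of $\rho(c)-\rho(c)^{-1}$ under the Mayer-Vietoris map $H^0(c;\mathfrak{sl}_2)\to H^1(\Sigma;\mathfrak{sl}_2)$, with coefficients twisted by $\rho$.

If two curves $a,b$ cross, then
\begin{equation}\label{eq:bracket}
\omega(\xi_a,\xi_b)\not\equiv0.
\end{equation}
Otherwise $f_b$ would be invariant under $\Phi_a$, hence under $\tau_a$, contrary to Theorem~\ref{thm:basis}.

\subsection{The dynamics of one multi-twist}

Let $\sigma=\tau_{a_1}^{n_1}\cdots\tau_{a_k}^{n_k}$ be a multi-twist and $M_\sigma\subset M$ the open set where all $f_{a_i}\neq\pm2$. The flows $\Phi_{a_i}$ define an action $\theta\mapsto\Phi^\theta$ of the torus $(\R/2\pi\Z)^k$ on $M_\sigma$. It preserves the map $t_\sigma:=(n_1\vartheta_{a_1},\ldots,n_k\vartheta_{a_k})$, and
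\[
\sigma(x)=\Phi^{t_\sigma(x)}(x).
\]
Define the \emph{shear} of $\sigma$ by
\begin{equation}\label{eq:shear}
S_\sigma:=\sum_{i=1}^kn_i\,\eta_{a_i}\otimes d\vartheta_{a_i}=\sum_{i=1}^kn_i\,\frac{\xi_{a_i}\otimes df_{a_i}}{4-f_{a_i}^2}.
\end{equation}
It is a rational field of endomorphisms of $TX^\circ$. It lies in the symplectic Lie algebra, is invariant under the torus, and satisfies $S_\sigma^2=0$. The chain rule gives
\begin{equation}\label{eq:derivative}
(D\sigma^m)_x=(D\Phi^{\theta})_x\circ\exp\big(mS_\sigma(x)\big),\qquad \theta=m\,t_\sigma(x).
\end{equation}

Let $T_\sigma(x)$ be the identity component of the closed subgroup generated by $t_\sigma(x)$. It is the subtorus annihilated by all $\chi\in\Z^k$ with $\chi\cdot t_\sigma(x)\in2\pi\Q$. The closure of $\langle\sigma\rangle x$ contains $T_\sigma(x)\cdot x$. Since the $f_{a_i}$ are algebraically independent, $T_\sigma(x)$ is the whole torus for $\nu$-almost every $x$.

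\begin{lem}\label{lem:twist}
Let $\mathcal E$ be a tensor bundle of $X^\circ$.
\begin{enumerate}
\item Let $\mu$ be a finite $\sigma$-invariant measure on $M_\sigma$ and $T$ a subtorus. The restriction of $\mu$ to $\{x:T_\sigma(x)=T\}$ is $T$-invariant.
\item A finite $\sigma$-invariant measure on the Grassmann bundle of $\mathcal E|_{M_\sigma}$ is carried by $S_\sigma$-invariant subspaces.
\item A $\sigma$-invariant algebraic subbundle of $\mathcal E$, defined on a Zariski open set, is preserved by the local flows of $\eta_{a_1},\ldots,\eta_{a_k}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\varphi$ be bounded and continuous. Its Birkhoff averages at $x$ converge to its average under the closed group generated by $t_\sigma(x)$. If $T_\sigma(x)=T$ and $\theta\in T$, this limit is the same for $\varphi$ and $\varphi\circ\Phi^\theta$. Now integrate.

(2) Almost every subspace $V\subset\mathcal E_x$ is recurrent, so $D\sigma^{m_j}V\to V$ for some $m_j\to\infty$. We may assume that $m_jt_\sigma(x)\to\theta$, and then $\Phi^\theta(x)=x$. As $S_\sigma$ is nilpotent, $\exp(mS_\sigma)V$ converges to an $S_\sigma$-invariant subspace $V_\infty$. By \eqref{eq:derivative}, $V=D\Phi^\theta V_\infty$. Since $D\Phi^\theta$ commutes with $S_\sigma$, the claim follows.

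(3) Let $\mathcal V$ be the subbundle. Applying (2) to the image of $\nu$ under $x\mapsto\mathcal V_x$ shows that $S_\sigma$ preserves $\mathcal V$. By \eqref{eq:derivative}, $\mathcal V_{\Phi^\theta(x)}=D\Phi^\theta\mathcal V_x$ whenever $\theta$ is a multiple of $t_\sigma(x)$. For almost every $x$ these multiples are dense. So the flows preserve $\mathcal V$ on $M$. The infinitesimal form of this property is algebraic, and therefore holds on $X$.
\end{proof}

\section{The skeleton of the proof}\label{sec:skeleton}

From now on $\Gamma$ is as in Theorem~\ref{thm:main}. Let $\T$ be the set of multi-twists in $\Gamma$, and $\Cu$ the set of curves that occur in them. The group $\Gamma$ permutes both sets.

Join two curves of $\Cu$ by an edge when they cross. The resulting graph is connected, and $\Cu$ fills $\Sigma$. Indeed, each component of the graph fills a subsurface. If these were proper subsurfaces, their boundary curves would form a nonempty $\Gamma$-invariant family of disjoint curves. Such a family is finite, contrary to irreducibility.

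\subsection{Two algebraic lemmata}

\begin{lem}\label{lem:hyp}
Let $G$ be an irreducible subgroup of $\Mod(\Sigma)$. No hypersurface of $X$ has a finite $G$-orbit. Consequently, every proper $G$-invariant Zariski closed subset of $X$ has codimension at least two, and every $G$-invariant rational function is constant.
\end{lem}

\begin{lem}[Key Lemma]\label{lem:key}
There are a finite set $\T_0\subset\T$ and a nonempty Zariski open set $U\subset X^\circ$ such that the following holds at every $x\in U$.
\begin{enumerate}
\item[(i)] For each $\sigma\in\T_0$, the curves $a_i$ of $\sigma$ satisfy $f_{a_i}(x)\neq\pm2$, and the vectors $\xi_{a_i}(x)$ are linearly independent.
\item[(ii)] The shears $S_\sigma(x)$, $\sigma\in\T_0$, generate the Lie algebra $\spl(T_xX)$.
\item[(iii)] If $x\in M$, then $T_\sigma(x)$ is nontrivial for some $\sigma\in\T_0$.
\end{enumerate}
\end{lem}

We assume both lemmata in the rest of this section, and write $U_M:=U\cap M$. By (ii), at a point of $U_M$ the shears of $\T_0$ have no common invariant subspace other than zero and the whole tangent space. By (i) and (iii), one of the orbits $T_\sigma(x)\cdot x$ has positive dimension.

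\subsection{Ergodicity}\label{sec:erg}

Let $A\subset M$ be an invariant Borel set. By Lemma~\ref{lem:twist}(1) applied to $\mathbf 1_A\nu$, we have $\eta_a\mathbf 1_A=0$ on $U_M$, in the sense of distributions, for every curve $a$ of $\T_0$. These vector fields span the tangent spaces, since the images of the shears span a nonzero invariant subspace. So $\mathbf 1_A$ is almost everywhere locally constant on $U_M$, and hence on $\Gamma U_M$. By Lemma~\ref{lem:hyp}, the complement of $\Gamma U_M$ in $M$ is an algebraic set of codimension at least two. Therefore $\Gamma U_M$ is connected and has full measure, and $\nu(A)\in\{0,1\}$.

\subsection{Orbit closures}\label{sec:orbits}

Let $Z\subset M$ be a closed invariant set that meets $U_M$. We prove that $Z=M$. Choose a connected real-analytic submanifold $Y\subset Z\cap U_M$ of maximal dimension. Since $Z$ contains the orbits $T_\sigma(x)\cdot x$ of its points, $\dim Y\geq1$.

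Fix $\sigma\in\T_0$. Let $L$ be the group of all $\chi\in\Z^k$ such that $\chi\cdot t_\sigma$ is constant on $Y$ with value in $2\pi\Q$, and let $T$ be the subtorus that $L$ annihilates. Then $T_\sigma(y)=T$ for all $y$ outside a countable union of proper analytic subsets of $Y$. As $Z$ is closed, $T\cdot Y\subset Z$. By maximality, the $T$-orbits are tangent to $Y$.

If $v$ is tangent to $Y$, then $dt_\sigma(v)$ is annihilated by $L$, so it lies in the Lie algebra of $T$. By \eqref{eq:shear}, $S_\sigma v$ is the infinitesimal action of $dt_\sigma(v)$. Thus $S_\sigma v$ is tangent to $Y$. This holds for every $\sigma\in\T_0$, so $Y$ is open by (ii). Hence $\nu(Z)>0$, and $Z=M$ by ergodicity.

\subsection{Invariant measures}\label{sec:measures}

Let $\mu$ be an ergodic $\Gamma$-invariant probability measure with $\mu(U_M)>0$. We prove that $\mu=\nu$, using the following result.

\begin{thm}[De Philippis-Rindler {\cite[Cor.~1.12]{DR16}}]\label{thm:DR}
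Let $K_1,\ldots,K_r$ be one-dimensional normal currents on $\R^r$, and let $\mu_0$ be a Radon measure that is absolutely continuous with respect to the mass measure of each $K_j$. If the directions of $K_1,\ldots,K_r$ span $\R^r$ at $\mu_0$-almost every point, then $\mu_0$ is absolutely continuous with respect to Lebesgue measure.
\end{thm}

Let $V_x\subset T_xM$ be the sum of the tangent spaces to the orbits $T_\sigma(x)\cdot x$, over all $\sigma\in\T$ with $x\in M_\sigma$. This is a Borel, $\Gamma$-equivariant field of subspaces, and it is nonzero on $U_M$. By Lemma~\ref{lem:twist}(2) and (ii), $V_x=T_xM$ for $\mu$-almost every $x\in U_M$.

There are only countably many multi-twists, subtori and rational vectors in their Lie algebras. So we can find $\sigma_1,\ldots,\sigma_{2d}\in\T$, subtori $T_j$, vector fields $w_j$ coming from the action of $T_j$, and a Borel set $A$ with $\mu(A)>0$, such that $w_1,\ldots,w_{2d}$ are linearly independent on $A$ and
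\[
A\subset E_j:=\{x\in M_{\sigma_j}:T_{\sigma_j}(x)=T_j\}\qquad\text{for all }j.
\]
By Lemma~\ref{lem:twist}(1), the current $w_j\,\mu|_{E_j}$ has no boundary in $M_{\sigma_j}$. After multiplication by a cutoff function in a chart, it is a normal current. Theorem~\ref{thm:DR} shows that $\mu|_A$ is absolutely continuous. The absolutely continuous part of $\mu$ is therefore nonzero, and it is invariant. Since $\mu$ and $\nu$ are ergodic, $\mu=\nu$.

\subsection{Strong ergodicity}\label{sec:strong}

Suppose that the sets $A_j$ are almost invariant and that $\nu(A_j)\to p\in(0,1)$. Put $\varphi_j:=\mathbf 1_{A_j}-p$. Every weak limit of $(\varphi_j)$ in $L^2$ is invariant and has mean zero, so $\varphi_j\to0$ weakly.

After extraction, the sequence has a microlocal defect measure \cite{Ger91}. This is a positive Radon measure $\mu$ on the cosphere bundle of $M$ such that
\[
\langle B\varphi_j,\varphi_j\rangle\longrightarrow\int b\,d\mu
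\]
for every classical pseudodifferential operator $B$ of order zero with compactly supported kernel and principal symbol $b$. Principal symbols are natural under diffeomorphisms and $\|\varphi_j\circ\gamma-\varphi_j\|_2\to0$, so $\mu$ is $\Gamma$-invariant. Its projection to $M$ is the limit of $\varphi_j^2\nu$. This limit is $p(1-p)\nu$, because $\varphi_j^2=(1-2p)\varphi_j+p(1-p)$.

By Lemma~\ref{lem:twist}(2), at some point of $U_M$ there is a line of covectors invariant under all shears of $\T_0$. This contradicts (ii).

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be the normalizer of $\Gamma$ and put $\N:=M\setminus HU$. It is an $H$-invariant algebraic set, of codimension at least two by Lemma~\ref{lem:hyp}. The group $H$ permutes the $\Gamma$-orbits and the ergodic $\Gamma$-invariant measures, and it preserves $\nu$. So (1) follows from Subsection~\ref{sec:orbits}, and (2) from Subsection~\ref{sec:measures} and the ergodic decomposition. Subsections~\ref{sec:erg} and~\ref{sec:strong} prove (3).
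\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:two} and~\ref{thm:normal}]
In both cases the curves of the multi-twists in $\Gamma$ fill $\Sigma$, so $\Gamma$ is irreducible. This proves Theorem~\ref{thm:two}.

If $\Gamma$ is normal, then $\N$ is a proper closed $\Mod(\Sigma)$-invariant set, so it contains no dense $\Mod(\Sigma)$-orbit. On a Deroin-Tholozan component, every infinite $\Mod(\Sigma)$-orbit is dense \cite{BFM24}. Hence all points of $\N$ have finite orbits, and an ergodic measure carried by $\N$ has finite support. On a closed surface, every representation with dense image in $\SU$ has a dense $\Mod(\Sigma)$-orbit \cite{PX02}, so it lies outside $\N$.
\end{proof}

\begin{rem}\label{rem:fixed}
Let $M$ be a Deroin-Tholozan component and $a$ a curve enclosing two punctures. The manifold $M$ is a toric $\CP^{d}$, and $\vartheta_a$ is extremal over a facet of the moment simplex \cite{DT19}. So $\tau_a$ fixes a hyperplane pointwise. Choose a mapping class $\gamma$ such that $a$ and $b=\gamma a$ fill. Since $d\geq2$, the hyperplane meets its image under $\gamma$ for homological reasons. Thus $\langle\tau_a,\tau_b\rangle$ has a fixed point, and $\N\neq\emptyset$.
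\end{rem}

\section{Invariant hypersurfaces}\label{sec:hyp}

In this section we prove Lemma~\ref{lem:hyp} by reducing it to Lemma~\ref{lem:finite}. The difficulty is that a hypersurface need not be the zero set of a regular function. We then describe the hypersurfaces on which the shears have poles.

\subsection{Some dimension counts}

Suppose that $\Sigma$ is a sphere. Let $C_i\subset\SL(2,\C)$ be the conjugacy class of trace $t_i$, with eigenvalues $\lambda_i^{\pm1}$ on the unit circle. The two eigenlines identify $C_i$ with the complement of the diagonal in $\CP^1\times\CP^1$. Since $\bar\lambda_i=\lambda_i^{-1}$, complex conjugation exchanges the two rulings. Let $W_k:=C_1\times\dots\times C_k$ and let $B_k\colon W_k\to\SL(2,\C)$ be the product map. Then
\[
R=\{\tr B_{n-1}=t_n\}\subset W_{n-1}.
\]

The map $B_k$ is a submersion at every tuple with finite centralizer, and so is the product of $h$ commutators on $\SL(2,\C)^{2h}$ \cite{Gol84}. The remaining tuples lie in the centralizer of a nonzero element of $\mathfrak{sl}_2$. They form sets of dimension $2$ and $2h+2$ respectively. Hence the fibres of the two maps have dimension at most
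\begin{equation}\label{eq:dim}
\max(2k-3,\,2)\qquad\text{and}\qquad\max(6h-3,\,2h+2).
\end{equation}

For $B\neq\pm I$ and $u\in\C$, the set $\{A\in C_k:\tr(BA)=u\}$ is the affine part of a conic of bidegree $(1,1)$ other than the diagonal. If it is reducible, it consists of one line of each ruling. In that case $\tr(BA)$ is constant over all $A$ with a given $\lambda_k$-eigenline. This forces $B$ to preserve that line, with an eigenvalue $\beta$ such that
\begin{equation}\label{eq:beta}
\beta\lambda_k+(\beta\lambda_k)^{-1}=u.
\end{equation}

\begin{lem}\label{lem:irr}
For $k\geq3$ and $u\in\C$, the set $\{\tr B_k=u\}$ is irreducible. The variety $R$ is irreducible and normal.
\end{lem}

\begin{proof}
Project the set to $W_{k-1}$. Where $B_{k-1}\neq\pm I$ the fibres are conics, and by \eqref{eq:beta} the generic one is irreducible. By \eqref{eq:dim}, the part above $\{B_{k-1}=\pm I\}$ has dimension at most $\max(2k-3,4)<2k-1$. So there is only one component of dimension $2k-1$.

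The equation of $R$ in the smooth variety $W_{n-1}$ is critical only at commuting tuples. These have codimension at least two in $R$, so $R$ is reduced and normal.
\end{proof}

\subsection{Real divisors}

\begin{lem}\label{lem:real}
For every hypersurface $D\subset X$, a positive multiple of $D+\overline D$ is the divisor of a regular function.
\end{lem}

\begin{proof}
\emph{Spheres.} We show that conjugation acts by $-1$ on $\Cl(R)\otimes\Q$, where $\Cl$ is the divisor class group. It does so on $\Cl(W_{n-2})$, because it exchanges the two rulings of each factor, and their sum is the class of the removed diagonal.

Consider the conic bundle $p\colon R\to W_{n-2}$. Its generic fibre is a smooth affine conic, which has a finite class group. So $\Cl(R)\otimes\Q$ is generated by the hypersurfaces $E$ that do not dominate the base. By \eqref{eq:dim}, the part of $R$ above $\{B_{n-2}=\pm I\}$ has codimension at least two. Hence each such $E$ dominates a hypersurface $H\subset W_{n-2}$.

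If the generic conic over $H$ is irreducible, a multiple of $E$ is $p^*H$, and we are done. Otherwise \eqref{eq:beta}, with $k=n-1$ and $u=t_n$, gives $|\beta|=1$. So $\tr B_{n-2}$ is a real constant $r$ on $H$. As $n-2\geq3$, Lemma~\ref{lem:irr} shows that $H$ is the whole level set $\{\tr B_{n-2}=r\}$. Its preimage has two components, one for each ruling, and conjugation exchanges them. Therefore the divisor of $\tr B_{n-2}-r$ on $R$ is a multiple of $E+\overline E$. This proves the claim.

It follows that a multiple of the preimage of $D+\overline D$ is the divisor of some $P\in\C[R]$. This divisor is $\SL(2,\C)$-invariant. Since $\SL(2,\C)$ is connected and has no nontrivial character, $P$ is invariant and descends to $X$.

\emph{Closed surfaces.} The space $X^\circ$ is homeomorphic to the moduli space of stable Higgs bundles \cite{Hit87,Sim94}. The latter contains $T^*M$ as an open set, whose complement has complex codimension at least two because $g\geq3$ \cite[Thm.~II.6]{Fal93}. So the restriction $H^2(X^\circ;\Q)\to H^2(M;\Q)$ is injective.

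The line bundle of $D+\overline D$ is defined over $\R$. Its restriction to $M$ is thus the complexification of a real line bundle, and has torsion first Chern class. Hence the class of $D+\overline D$ vanishes in $H^2(X^\circ;\Q)$.

On a smooth projective compactification of $X^\circ$, the closure of $D+\overline D$ is then rationally homologous to a combination of boundary divisors. The variety $X$ is unirational \cite{RBC96}, so the Picard group of the compactification injects into its second cohomology. A multiple of $D+\overline D$ is therefore principal on $X^\circ$, and on $X$ by normality.
\end{proof}

\subsection{End of the proof}

\begin{lem}\label{lem:units}
The units of $\C[X]$ are constant.
\end{lem}

\begin{proof}
Let $c$ be a curve. We first check that $f_c^2-4$ is not a square in $\C(X)$. Otherwise, by normality, $\lambda^2-f_c\lambda+1=0$ has two regular solutions $\lambda^{\pm1}$. The twists along curves disjoint from $c$, including $c$, permute these solutions and generate a group under which only $c$ has a finite orbit. By Lemma~\ref{lem:finite}, $\lambda$ and $\lambda^{-1}$ are polynomials in $f_c$, which is absurd.

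Let $P$ be a unit. A complex orbit $s\mapsto\Phi_c^s(x)$ is a regular function of $e^{is}\in\C^*$. So $P$ restricts to a monomial on it, and $\eta_cP=ikP$ with $k$ a locally constant integer. Then $(\xi_cP/P)^2=k^2(f_c^2-4)$, which forces $k=0$. Thus $P$ is invariant under every Dehn twist, and is constant by Lemma~\ref{lem:finite}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hyp}]
Suppose that $D$ has a finite $G$-orbit. Then so does $D+\overline D$. Let $P$ be given by Lemma~\ref{lem:real}. By Lemma~\ref{lem:units}, the line spanned by $P$ has a finite orbit. By Lemma~\ref{lem:finite}, $P$ is constant, a contradiction.

The hypersurfaces contained in a proper invariant closed set have finite orbits. So do those contained in a fibre of a nonconstant invariant rational function. This gives the two consequences.
\end{proof}

\subsection{The parabolic loci}

\begin{lem}\label{lem:parabolic}
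For every curve $a$, the divisors of $f_a-2$ and $f_a+2$ are nonzero and reduced. If $a$ and $a'$ are distinct and disjoint, the divisors of $f_a^2-4$ and $f_{a'}^2-4$ have no common component.
\end{lem}

\begin{proof}
The divisors are nonzero by Lemma~\ref{lem:units}.

The condition $\rho(a)=\pm I$ has codimension at least two. Indeed, by \eqref{eq:dim} it defines a subset of $R$ of dimension at most $2n-5$ for a sphere, where $\dim R=2n-3$. For a closed surface, where $\dim R=6g-3$, the subset has dimension at most $6g-5$ if $a$ separates, and at most $6g-6$ otherwise. So at a generic point of a component of $\{f_a=\pm2\}$, the representation $\rho$ is irreducible and $\rho(a)$ is parabolic.

Suppose that $df_a=0$ there, that is, $\xi_a=0$. By Mayer-Vietoris, the image under $\rho$ of the fundamental group of some component of $\Sigma\setminus a$ centralizes a nonzero element of $\mathfrak{sl}_2$. This element commutes with $\rho(a)$, so it is nilpotent, and the image is abelian and unipotent up to sign. On a sphere this is impossible, because the component contains a puncture. If $\Sigma$ is closed and $a$ separates, then $a$ is a product of commutators in the component, and $\rho(a)=I$. If $a$ does not separate, the two boundary curves have parabolic images with the same fixed line. The gluing element conjugates one to the other, so it preserves this line, and $\rho$ is reducible. Each case is a contradiction, so the divisors are reduced.

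Finally, let $D$ be a common component for $a$ and $a'$. Then $\overline D$ is one too. Let $G$ be generated by the twists along all curves disjoint from $a$ and $a'$, including these two. The only curves with a finite $G$-orbit are $a$ and $a'$, and $D$ has a finite $G$-orbit. Let $P$ have divisor $m(D+\overline D)$. By Lemmata~\ref{lem:units} and~\ref{lem:finite}, the three regular functions
\[
P,\qquad (f_a^2-4)^{2m}/P,\qquad (f_{a'}^2-4)^{2m}/P
\]
belong to the polynomial ring $\C[f_a,f_{a'}]$. There $P$ divides two coprime elements. So $P$ is constant, which is absurd.
\end{proof}

\section{Proof of the Key Lemma}\label{sec:key}

\subsection{The twist flows span}

\begin{lem}\label{lem:span}
The vector fields $\xi_c$, $c\in\Cu$, span the tangent space at a generic point of $X$.
\end{lem}

\begin{proof}
They span a $\Gamma$-invariant distribution $\mathcal D$ on a Zariski open set. Let $r$ be its rank. By Lemma~\ref{lem:twist}(3), the fields $\eta_c$ preserve $\mathcal D$. They also generate it locally, so $\mathcal D$ is integrable.

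Let $\Lambda$ be the group generated by the $\tau_c$, $c\in\Cu$. For each $c$, bending by
\[
\big((I+z\rho(c))(I+z\rho(c)^{-1})^{-1}\big)^{\pm1}\in\SL(2,\C)
\]
is a rational family of birational maps of $X$. It is the identity at $z=0$ and $\tau_c^{\pm1}$ at $z=1$. For small $z$ it moves points along the flow of $\xi_c$.

For a word $w$ of length $l$ in the $\tau_c^{\pm1}$, compose these families to get a rational map $\Psi_w\colon X\times\C^l\dashrightarrow X$. Let $Y_w\subset X\times X$ be the Zariski closure of the set of pairs $(x,\Psi_w(x,z))$. It is irreducible and contains the graph of $w$. For small $z$, the point $\Psi_w(x,z)$ lies on the local leaf of $\mathcal D$ through $x$. Hence $\dim Y_w\leq2d+r$. Moreover $Y_{ww'}$ contains both $Y_w$ and $Y_{w'}$. If $Y_w$ has maximal dimension, it therefore contains the graphs of all elements of $\Lambda$.

It remains to see that these graphs are Zariski dense in $X\times X$. This is Artin's classical argument. If they are not, there is a relation
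\[
\sum_{i=1}^sg_i\cdot(P_i\circ\gamma)=0\qquad\text{for all }\gamma\in\Lambda,
\]
with $g_i\in\C(X)$, $g_1=1$, and linearly independent $P_i\in\C[X]$. Take $s$ minimal. Composing with $\delta\in\Lambda$ and subtracting gives a shorter relation with coefficients $g_i\circ\delta-g_i$. So the $g_i$ are $\Lambda$-invariant. Since $\Cu$ fills, $\Lambda$ is irreducible, and the $g_i$ are constant by Lemma~\ref{lem:hyp}. Taking $\gamma=1$ contradicts the independence of the $P_i$. Hence $r=2d$.
\end{proof}

\subsection{The Lie algebra of the shears}

Let $\h$ be the Lie algebra over $\C(X)$ generated by the $S_\sigma$, $\sigma\in\T$. It is $\Gamma$-invariant. The next lemma is the usual open orbit argument, as in Gromov's open-dense theorem.

\begin{lem}\label{lem:hull}
There is a $\Gamma$-invariant open set $X_1\subset X^\circ$, with complement of codimension at least two, over which $\h$ is a bundle of Lie subalgebras $\h_x\subset\spl(T_xX)$, all conjugate under linear symplectic isomorphisms.
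\end{lem}

\begin{proof}
On its maximal domain of definition, $\h$ gives a $\Gamma$-invariant, $\mathrm{Sp}(2d,\C)$-equivariant map from the bundle of symplectic frames to a Grassmannian of $\spl(2d,\C)$. Let $\Omega$ be the closure of the image. An $\mathrm{Sp}(2d,\C)$-invariant rational function on $\Omega$ gives a $\Gamma$-invariant rational function on $X$, which is constant by Lemma~\ref{lem:hyp}. By Rosenlicht's theorem, $\Omega$ has an open orbit. The points whose frames map to this orbit form a nonempty invariant open set $X_1$. Lemma~\ref{lem:hyp} bounds the codimension of its complement.
\end{proof}

For $x\in X_1$, let $\Delta_x$ be the set of nonzero $u\in T_xX$ such that the rank one map $u\otimes\omega(u,\cdot)$ belongs to $\h_x$. By Lemma~\ref{lem:hull}, the spans of the $\Delta_x$ form a $\Gamma$-invariant algebraic subbundle $\mathcal V$ over $X_1$.

\begin{lem}\label{lem:transvections}
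We have $\mathcal V=TX_1$.
\end{lem}

\begin{proof}
Let $a\in\Cu$ be a curve of $\sigma\in\T$, and let $x$ be a generic point of a component of $\{f_a=\pm2\}$. Then $x\in X_1$. By Lemma~\ref{lem:parabolic}, $\xi_a(x)\neq0$ and the other curves of $\sigma$ have trace different from $\pm2$ at $x$. By \eqref{eq:shear}, $(4-f_a^2)S_\sigma$ is a section of $\h$ near $x$, whose value at $x$ is a nonzero multiple of $\xi_a\otimes df_a$. Thus $\xi_a(x)\in\Delta_x$.

We continue with cofactors, as in the Darboux-Jouanolou theory of invariant hypersurfaces \cite{Jou79}. Let $v$ be a derivation of $\C[X]$ that is $\omega$-orthogonal to $\mathcal V$. By the above, $vf_a$ vanishes on the reduced divisors of $f_a\mp2$. Since $X$ is normal, the functions
\[
g_a^\pm:=\frac{vf_a}{f_a\mp2}
\]
are regular on $X$.

Fix a normal projective compactification of $X$. Along a boundary divisor with local equation $y$, write a nonzero rational function $f$ as $y^me$, with $e$ a local unit. Then $vf/f=m\,vy/y+ve/e$ has a pole of order bounded independently of $f$. Hence all the $g_a^\pm$ lie in one finite-dimensional vector space $Q\subset\C[X]$. If $vf_a\neq0$, then
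\[
f_a=2\,\frac{g_a^++g_a^-}{g_a^+-g_a^-}.
\]
The nonzero elements of $Q$ have only finitely many orders along each boundary divisor. So these $f_a$ have bounded poles at the boundary, and lie in a finite-dimensional space. By Theorem~\ref{thm:basis}, $vf_a=0$ for all but finitely many $a\in\Cu$.

Finitely many such derivations $v$ span $\mathcal V^\perp$ generically. Therefore the set of $a\in\Cu$ for which $\xi_a$ is not a section of $\mathcal V$ is finite. It is also $\Gamma$-invariant, hence empty. Lemma~\ref{lem:span} concludes the proof.
\end{proof}

\begin{lem}\label{lem:blocks}
For $x\in X_1$, there is an orthogonal decomposition $T_xX=V_1\oplus\dots\oplus V_l$ into symplectic subspaces such that $\h_x=\spl(V_1)\oplus\dots\oplus\spl(V_l)$.
\end{lem}

\begin{proof}
Join $u,u'\in\Delta_x$ when $\omega(u,u')\neq0$, and consider the spans $V_j$ of the components of this graph. They are pairwise orthogonal and span $T_xX$. So they are symplectic and their sum is direct.

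Identify $\spl(T_xX)$ with $\Sym^2T_xX$, so that $u^2\in\h_x$ for $u\in\Delta_x$. Suppose that $\Sym^2V\subset\h_x$ and that $u\in\Delta_x$ is not orthogonal to $V$. For $w\in V$, the bracket $[u^2,w^2]$ is a nonzero constant times $\omega(u,w)\,uw$. The vectors $w$ with $\omega(u,w)\neq0$ span $V$, so $\Sym^2(V+\C u)\subset\h_x$. By induction, $\spl(V_j)\subset\h_x$.

Conversely, $\exp(\h_x)$ preserves $\Delta_x$ and permutes the finitely many $V_j$. By continuity it preserves each of them.
\end{proof}

\subsection{There is only one block}

\begin{lem}\label{lem:sp}
We have $\h_x=\spl(T_xX)$ for every $x\in X_1$.
\end{lem}

\begin{proof}
The $V_j$ are the irreducible summands of $T_xX$ under $\h_x$. By Lemma~\ref{lem:hull} they form holomorphic subbundles locally on $X_1$. Let $\omega_j$ be the local $2$-form that agrees with $\omega$ on $V_j$ and has the other summands as its kernel.

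We first show that $d\omega_j=0$. Let $\sigma\in\T$ have curves $a_i$ and exponents $n_i$. By Lemma~\ref{lem:twist}(3), the fields $\eta_{a_i}$ preserve $\h$. They preserve $\omega$ too, and hence each $\omega_j$. Put $\kappa:=\sum n_i\vartheta_{a_i}\eta_{a_i}$. For any differential form $\varphi$,
\begin{equation}\label{eq:lie}
\mathcal L_\kappa\varphi=\sum_in_i\vartheta_{a_i}\,\mathcal L_{\eta_{a_i}}\varphi+S_\sigma\cdot\varphi,
\end{equation}
where $S_\sigma$ acts on forms as a derivation. Since $S_\sigma\in\h$, we have $S_\sigma\cdot\omega_j=0$, and so $\mathcal L_\kappa\omega_j=0$. Thus $\kappa$ and the $\eta_{a_i}$ preserve $d\omega_j$. Formula \eqref{eq:lie} now gives $S_\sigma\cdot d\omega_j=0$. As $\sigma$ is arbitrary, $\h_x$ annihilates $d\omega_j$. The group $\prod\mathrm{Sp}(V_j)$ contains $-1$, so it fixes no nonzero $3$-form. Hence $d\omega_j=0$.

Next we show that each $\xi_a$, $a\in\Cu$, lies in a single block. Work near a generic point of a component of $\{f_a=2\}$. This point is in $X_1$, and $y:=4-f_a^2$ is a local coordinate there by Lemma~\ref{lem:parabolic}. One of the blocks, say $V_1$, has a local section $w$ with $wy\neq0$. Put
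\[
\omega':=\omega_2+\dots+\omega_l,\qquad\beta:=\iota_{\xi_a}\omega'.
\]
The form $\omega'$ is closed and is preserved by $\eta_a=-\xi_a/\sqrt y$. So $\beta/\sqrt y$ is closed, that is, $2y\,d\beta=dy\wedge\beta$. Since $\iota_w\beta=0$, contracting with $w$ gives
\[
2y\,\mathcal L_w\beta=(wy)\,\beta.
\]
If $\beta\neq0$, write $\beta=y^m\beta'$ with $m$ an integer and $\beta'$ holomorphic and not divisible by $y$. The equation yields $(2m-1)(wy)\beta'=0$ along $\{y=0\}$, which is impossible. So $\beta=0$, and $\xi_a$ is a local section of $V_1$.

It follows that $\xi_a\otimes df_a\in\h$ on an open set, and hence on all of $X_1$. A rank one element of $\bigoplus\spl(V_j)$ lies in one summand. So at every $x\in X_1$, the vector $\xi_a(x)$ belongs to a single block.

By \eqref{eq:bracket} and Lemma~\ref{lem:span}, we can choose $x\in X_1$ at which the $\xi_c(x)$ span $T_xX$ and $\omega(\xi_a,\xi_b)(x)\neq0$ for all crossing pairs in $\Cu$. Crossing curves then give vectors in the same block. The graph of $\Cu$ is connected, so $l=1$.
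\end{proof}

\subsection{Rational angles}

We use Laurent's theorem \cite{Lau84}: an irreducible subvariety of $(\C^*)^r$ in which torsion points are Zariski dense is the translate of a subtorus by a torsion point.

\begin{lem}\label{lem:torsion}
There are curves $a_1,\ldots,a_{2d+1}\in\Cu$ such that the points of $X$ at which all $f_{a_j}$ belong to $2\cos(\pi\Q)$ are not Zariski dense.
\end{lem}

\begin{proof}
By Lemmata~\ref{lem:units} and~\ref{lem:parabolic}, the function $f_c-2$ is determined up to a scalar by its zero set. So only finitely many curves $c$ have $\{f_c=2\}$ inside a given finite union of hypersurfaces. Since $\Cu$ is infinite, we can choose the $a_j$ inductively so that $\{f_{a_j}=2\}$ has a component that is not contained in $\{f_{a_i}=\pm2\}$ for any $i<j$.

Let $z_j$ be a root of $z^2-f_{a_j}z+1$, and let $F_j:=\C(X)(z_1,\ldots,z_j)$. Along the chosen component, $F_{j-1}$ is unramified, whereas $f_{a_j}^2-4$ vanishes to order one. So $F_j/F_{j-1}$ is a quadratic extension, whose involution inverts $z_j$.

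The functions $z_j$ define a map from an irreducible finite cover of $X$ to $(\C^*)^{2d+1}$, with image of dimension at most $2d$. If the points in question were Zariski dense, Laurent's theorem would give a relation $z_1^{k_1}\cdots z_j^{k_j}=1$ with $k_j\neq0$, for some $j$. Applying the involution of $F_j/F_{j-1}$ gives $z_j^{2k_j}=1$. This is absurd, since $f_{a_j}$ is not constant.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
By Lemma~\ref{lem:sp}, finitely many iterated brackets of shears form a basis of the symplectic Lie algebra over $\C(X)$. They form a basis at every point of a nonempty Zariski open set. Let $\T_0$ consist of the multi-twists involved in these brackets, together with multi-twists containing the curves of Lemma~\ref{lem:torsion}. Then (ii) holds on a Zariski open set. So does (i), because traces of distinct disjoint curves are algebraically independent.

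Remove from the intersection of these open sets the Zariski closure of the points of Lemma~\ref{lem:torsion}, and call the result $U$. At each $x\in U\cap M$, some curve of some $\sigma\in\T_0$ has an angle outside $\pi\Q$. Then $T_\sigma(x)$ is nontrivial, which is (iii).
\end{proof}

\begin{thebibliography}{FGLM26}

\bibitem[Ban26]{Ban26} I. Banerjee, \emph{Monodromy action on character varieties for Lefschetz pencils}, arXiv:2608.01700.

\bibitem[Bou20]{Bou20} Y. Bouilly, \emph{On the Torelli group action on compact character varieties}, arXiv:2001.08397.

\bibitem[BFM24]{BFM24} Y. Bouilly, G. Faraco and A. Maret, \emph{Mapping class group orbit closures for Deroin-Tholozan representations}, arXiv:2411.10269.

\bibitem[BM26]{BM26} Y. Bouilly and A. Maret, \emph{Invariant measures for Deroin-Tholozan representations}, arXiv:2605.02823.

\bibitem[CD]{CD} S. Cantat and R. Dujardin, \emph{Invariant measures for large automorphism groups of projective surfaces}, Transform. Groups.

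\bibitem[CDM24]{CDM24} S. Cantat, C. Dupont and F. Martin-Baillon, \emph{Dynamics on Markov surfaces: classification of stationary measures}, preprint (2024).

\bibitem[CM12]{CM12} L. Charles and J. March\'e, \emph{Multicurves and regular functions on the representation variety of a surface in $SU(2)$}, Comment. Math. Helv. 87 (2012).

\bibitem[DR16]{DR16} G. De Philippis and F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016).

\bibitem[DT19]{DT19} B. Deroin and N. Tholozan, \emph{Supra-maximal representations from fundamental groups of punctured spheres to $PSL(2,\R)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

\bibitem[Fal93]{Fal93} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).

\bibitem[Fil25]{Fil25} S. Filip, \emph{Measure rigidity beyond homogeneous dynamics}, arXiv:2512.13865.

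\bibitem[FGLM26]{FGLM26} G. Forni, W. Goldman, S. Lawton and C. Matheus, \emph{Infinitesimal random dynamics of certain Veech groups on $SU(2)$-character varieties}, arXiv:2605.11298.

\bibitem[FM13]{FM13} L. Funar and J. March\'e, \emph{The first Johnson subgroups act ergodically on $SU_2$-character varieties}, J. Differential Geom. 95 (2013).

\bibitem[G\'er91]{Ger91} P. G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations 16 (1991).

\bibitem[Gol84]{Gol84} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Gol86]{Gol86} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[Gol97]{Gol97} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997).

\bibitem[Gol06]{Gol06} W. Goldman, \emph{Mapping class group dynamics on surface group representations}, Proc. Sympos. Pure Math. 74 (2006).

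\bibitem[GX11]{GX11} W. Goldman and E. Xia, \emph{Ergodicity of mapping class group actions on $SU(2)$-character varieties}, in Geometry, rigidity, and group actions, Univ. Chicago Press (2011).

\bibitem[GT]{GT} A. S. Golsefidy and N. Tamam, \emph{Closure of orbits of the pure mapping class groups in the character variety}, preprint.

\bibitem[Hit87]{Hit87} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem[Hue95]{Hue95} J. Huebschmann, \emph{Symplectic and Poisson structures of certain moduli spaces I}, Duke Math. J. 80 (1995).

\bibitem[Iva92]{Iva92} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, AMS (1992).

\bibitem[Jou79]{Jou79} J.-P. Jouanolou, \emph{\'Equations de Pfaff alg\'ebriques}, Lecture Notes in Math. 708, Springer (1979).

\bibitem[KPS03]{KPS03} L. Katzarkov, T. Pantev and C. Simpson, \emph{Density of monodromy actions on non-abelian cohomology}, Adv. Math. 179 (2003).

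\bibitem[Lau84]{Lau84} M. Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. 78 (1984).

\bibitem[Mar22]{Mar22} A. Maret, \emph{Ergodicity of the mapping class group action on Deroin-Tholozan representations}, Groups Geom. Dyn. 16 (2022).

\bibitem[MS80]{MS80} V. Mehta and C. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).

\bibitem[PX02]{PX02} J. Previte and E. Xia, \emph{Topological dynamics on moduli spaces II}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem[PS00]{PS00} J. Przytycki and A. Sikora, \emph{On skein algebras and $Sl_2(\C)$-character varieties}, Topology 39 (2000).

\bibitem[RBC96]{RBC96} A. Rapinchuk, V. Benyash-Krivetz and V. Chernousov, \emph{Representation varieties of the fundamental groups of compact orientable surfaces}, Israel J. Math. 93 (1996).

\bibitem[Saa24]{Saa24} F. Saadi, \emph{Non-ergodicity on the $SU(2)$-character varieties}, arXiv:2404.00372.

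\bibitem[Shi97]{Shi97} H. Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. 122 (1997).

\bibitem[Sim94]{Sim94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).

\end{thebibliography}

\end{document}
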